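# Invariant Gibbs flows for the defocusing nonlinear Schrödinger equation on every compact surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Wick-ordered defocusing NLS of any odd degree has a global flow preserving its Gibbs measure on every smooth compact surface, with or without boundary. The Galerkin approximations converge almost surely at an essentially optimal rate. The flow gives the only solutions whose time marginals are dominated by the Gibbs measure.

## 1. The problem and the result

Let $\mathcal M$ be a smooth compact Riemannian surface. If it has a boundary, impose Dirichlet or Neumann conditions. Let $A=1-\Delta$, with real orthonormal eigenfunctions $Ae_j=\lambda_j^2e_j$. Let $P_N$ project onto $E_N=\operatorname{span}\{e_j:\lambda_j\le N\}$, and put $S(t)=e^{-itA}$. We define $H^{-s}$ spectrally and set $H^{0-}=\bigcap_{s>0}H^{-s}$.

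Let $\mu$ be the law of $\sum g_je_j/\lambda_j$, where the $g_j$ are independent standard complex Gaussians. Let $V(z)$ be a real polynomial in $|z|^2$ of degree $m\ge2$ with positive leading coefficient, for example $|z|^{2m}/m$. Define the Wick-ordered functions
$$\sigma_K=\sum_{\lambda_j\le K}\lambda_j^{-2}e_j^2,\qquad Z^K_{\alpha\beta}(u)=\big(e^{-\sigma_K\partial_z\partial_{\bar z}}\partial_z^\alpha\partial_{\bar z}^\beta V\big)(P_Ku),$$
and put $V_N=\int Z^N_{00}$ and $F_N=Z^N_{01}$. These have limits $V_\infty$ and $F_\infty$. The probability measures $\rho_N\propto e^{-V_N}\mu$ converge to the Gibbs measure $\rho=\rho_\infty$ (see §2). We study
$$i\partial_tu=Au+F_\infty(u),\tag{1}$$
understood mode by mode in integrated form. In the example, $F_\infty(u)={:}|u|^{2m-2}u{:}$.

Let $\Phi_N^t$ be the flow of $i\partial_tu=Au+P_NF_N(u)$ on $E_N$. It conserves the $L^2$ norm. By Liouville's theorem it preserves the marginal of $\rho_N$ on $E_N$.

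### Previous results

Strong Gibbs dynamics was known only in special geometries.

* **Tori.** Bourgain [1] solved the cubic case on $\mathbb T^2$, and Deng–Nahmod–Yue [2] solved all odd powers. For the cubic equation see also [3] (irrational tori) and [4] (a potential on $\mathbb T^2$).
* **The disc with radial symmetry.** This case is due to Tzvetkov [5], Bourgain–Bulut [6] and Forlano–Wang [7].
* **The round sphere.** Burq–Camps–Sun–Tzvetkov treated the cubic equation with smoother Gaussian data [8] and announced the cubic Gibbs case [9].

On general surfaces and domains, Burq–Thomann–Tzvetkov [10] (cubic) and Oh–Thomann [11] (all powers) constructed weak solutions by compactness. That method gives no uniqueness, no flow, and no convergence of the approximations for given data.

### What is new

A *dominated solution* is a random solution of (1), on any probability space, with continuous coordinates $\langle u(t),e_j\rangle$, such that for every $T$ we have $\operatorname{Law}(u(t))\le C_T\,\rho$ for $|t|\le T$.

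**Theorem.** For every $\mathcal M$ and $V$ as above, there are a Borel set $\Sigma\subset H^{0-}$ with $\rho(\Sigma)=1$ and Borel maps $\Phi^t:\Sigma\to\Sigma$, $t\in\mathbb R$, with the following properties.

1. $\Phi^0=\mathrm{id}$, $\Phi^{t+s}=\Phi^t\Phi^s$, and $\Phi^t$ preserves $\rho$. For $\rho$-a.e. $u_0$, the path $\Phi^tu_0$ lies in $C(\mathbb R;H^{0-})$ and solves (1).
2. For $\rho$-a.e. $u_0$, all $T,\varepsilon>0$ and $0<s\le1$, and all sufficiently large integers $N$,
$$\sup_{|t|\le T}\|\Phi^tu_0-\Phi^t_NP_Nu_0\|_{H^{-s}}\le N^{-s+\varepsilon}.$$
3. Every dominated solution almost surely satisfies $u(t)=\Phi^tu(0)$ for all $t$.

The exponent $-s$ is optimal, as one sees at $t=0$. Part 3 shows that the solutions of [11] are unique and are functions of their initial data. To my knowledge, part 1 is new even for the cubic equation on the non-radial disc or on a generic surface, and for higher powers on the sphere. Unlike [2, 8], we do not obtain a multiscale expansion of the solution.

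### Method

We adapt the mechanism of Liang–Wang [12] for weakly dispersive NLS on the circle, which builds on [2, 13, 14]. Low frequencies act as a real potential on independent high frequencies. The dangerous interaction cancels because this action is unitary, and the others gain from decay in the transferred frequency.

On a general surface there is no lattice to count on, so we prove that decay by local PDE arguments (§3). We apply the mechanism to the *linearized* Galerkin flow. The cancellation makes its leading part almost nilpotent, which gives $\|D\Phi_N^t\|=N^{o(1)}$ (§§4–5). Independence then shows that the truncation error is $N^{-1+o(1)}$ (§6). Using invariance to control the approximations at all times follows Bourgain–Bulut [6].

## 2. Preliminaries

Constants $C,c>0$ may change from line to line. We write $\|\cdot\|$ for $L^2$ norms and operator norms, and $z^+=z$, $z^-=\bar z$.

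We use elliptic regularity, the inclusion $H^1(\mathcal M)\subset D(A^{1/8})$, and Weyl's law in the weak form $\dim E_\lambda=c\lambda^2+O(\lambda^{3/2})$. Agmon's inequality gives $\|f\|_\infty+\lambda^{-1}\|\nabla f\|_\infty\lesssim\lambda\|f\|$ on $E_\lambda$. Hence
$$\sum_{\lambda_j\le\lambda}e_j^2\lesssim\lambda^2,\qquad \sigma_{2K}-\sigma_K\lesssim1,\qquad\sigma_K\lesssim\log K,\qquad|\nabla\sigma_K|\lesssim K.\tag{2}$$

We also use Gaussian concentration and hypercontractivity. The latter says that $\|X\|_{L^p}\le p^{n/2}\|X\|_{L^2}$ for Hilbert-valued Gaussian polynomials of degree $n$ and $p\ge2$. For $h=(P_N-P_K)u$, the Wick binomial formula reads
$$Z^N_{\alpha\beta}=\sum_{a,b\ge0}\frac1{a!\,b!}Z^K_{\alpha+a,\beta+b}\,{:}h^a\bar h^b{:}\,.\tag{3}$$

**Lemma 1.** Let $2\le N\le N'<\infty$, and let $\zeta=\zeta(P_Nu)$ be Borel with $\|\zeta\|\le1$. For $p\ge2$,
$$\|\langle Z^{N'}_{\alpha\beta}-Z^N_{\alpha\beta},\zeta\rangle\|_{L^p(\mu)}\lesssim (p\log N)^CN^{-1}.$$

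*Proof.* Take $N\le K<K'\le2K$, condition on $P_Ku$, and apply (3) to $Z^{K'}_{\alpha\beta}-Z^K_{\alpha\beta}$. Only terms with $a+b\ge1$ occur. The covariance kernel of ${:}h^a\bar h^b{:}$ is $a!b!\,G(x,y)^{a+b}$, where $G=A^{-1}(P_{K'}-P_K)$ has norm at most $K^{-2}$.

Write $G(x,y)=\sum\psi_j(x)\psi_j(y)$. Multiplying a positive semidefinite kernel by $G(x,y)$ multiplies its operator norm by at most $\sup\sum\psi_j^2\lesssim1$. So each term has conditional $L^p$ norm $\lesssim p^CK^{-1}\|Z^K_{\alpha+a,\beta+b}\|_\infty$. The last factor has $L^p$ norm $\lesssim(p\log K)^C$. Now sum dyadically. ∎

Lemma 1 constructs $V_\infty$ and the coordinates of $F_\infty$. It bounds $\langle F_{N'},e_j\rangle$ in $L^p(\mu)$ uniformly in $j$ and $N'\le\infty$. It remains valid for $F_\infty-F_N$ when $\zeta\in E_N$.

Since $V_N\ge-C(\log N)^m$, Nelson's argument (see [11]) shows that $e^{-V_N}\to e^{-V_\infty}$ in every $L^p(\mu)$, $p<\infty$. Consequently $\rho_N\to\rho$ in total variation. Moreover, for $N\le N'\le\infty$ and every $k$,
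$$\rho_{N'}(B)\lesssim\mu(B)^{1/2},\qquad \rho_{N'}(B)\lesssim\rho_N(B)+O_k(N^{-k}).\tag{4}$$
For the second bound, discard the event $|V_{N'}-V_N|>1$.

**Parameters.** Let $N$ be large. Put
$$\ell=\log N,\qquad R=\exp((\log\ell)^2),\qquad L\sim\exp((\log\ell)^3),\quad L\text{ dyadic}.$$
For all fixed $C,c>0$ we have $(\log L)^C\ll\ell^c$, $\ell^C\ll R^c$, $R^C\ll L^c$ and $L^C\ll N^c$. An event is *negligible* if its probability is $O_k(N^{-k})$ for every $k$.

Let $Q=e^{-A/R^2}$. Its kernel is symmetric, nonnegative and $O(R^2)$, and $Q1\le1$. The norm $|y|_Q=\|Q(|y|^2)\|_\infty^{1/2}$ therefore satisfies
$$|y|_Q\lesssim R\|y\|,\qquad\|Q(yf)\|\le|y|_Q\|f\|.\tag{5}$$

The next lemma is the random tensor estimate of [14], proved by the method of [15].

**Lemma 2.** Let $X=\sum_{\mathbf j}B_{\mathbf j}\,{:}g_{j_1}^\pm\cdots g_{j_n}^\pm{:}$, with fixed signs and $\lambda_{j_i}\le N$. The $B_{\mathbf j}$ are deterministic forms on $E_N\times E_N$, of one fixed linear or antilinear type in each variable. Suppose that
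$$\Big|\sum_{\mathbf j}B_{\mathbf j}(f_{\mathbf j_I},w_{\mathbf j_{I^c}})\Big|\le\kappa$$
for every *splitting* $I\subset\{1,\dots,n\}$ and all families $f,w$ of unit $\ell^2(E_N)$ norm. Then $\|X\|\le\ell^n\kappa$ outside a negligible event.

*Proof.* Take independent copies $g^{(i)}$ and write $g=n^{-1/2}\sum g^{(i)}$. The Wick product equals $n^{n/2}\mathbb E[\prod_i (g^{(i)}_{j_i})^\pm\mid g]$, so Jensen's inequality decouples $X$. The noncommutative Khintchine inequality for matrices of size at most $d$ states
$$\Big\|\,\big\|\sum g_jB_j\big\|\,\Big\|_{L^p}\lesssim\sqrt{p+\log d}\ \max\Big(\big\|\sum B_jB_j^*\big\|,\big\|\sum B_j^*B_j\big\|\Big)^{1/2}.$$
Applying it $n$ times bounds the $L^p$ norm of $\|X\|$ by $C(p+\ell)^{n/2}\kappa$. Take $p=\ell^{3/2}$. ∎

## 3. Two-particle estimates

Let $\Psi(x,y)$ be a finite combination of products $e_i(x)e_j(y)$, and put $\Psi^\Delta(x)=\Psi(x,x)$. Call $\Psi$ *$\pm$-resonant* if, for some $\omega$, all pairs that occur satisfy $\lambda_i^2\pm\lambda_j^2\in[\omega,\omega+1)$.

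The next lemma is a collapsing estimate in the spirit of Klainerman–Machedon. Part (a) rests on a version of Sogge's small-ball bound for eigenfunctions. Part (c) follows the velocity averaging argument of Golse–Lions–Perthame–Sentis.

**Lemma 3.** Let $\Psi$ be $\pm$-resonant with $\|\Psi\|=1$, and let $M\ge R$.

(a) If $\lambda_j\le M$ and $\lambda_i\ge BM$ for all pairs, where $B\ge1$, then $\|\Psi^\Delta\|\lesssim M(B^{-1}+M^{-1})^{1/2}$.

(b) If $\lambda_i,\lambda_j\le M$ and the sign is $+$, then $\|\Psi^\Delta\|\lesssim M^{3/4}$.

(c) If $\lambda_i,\lambda_j\le M$ and the sign is $-$, then $\|(1-Q)\Psi^\Delta\|\lesssim MR^{-1/80}$.

*Proof.* Cover $\mathcal M$ by finitely many isothermal charts onto discs or half-discs. On a half-disc, reflect functions oddly (Dirichlet) or evenly (Neumann). This preserves $H^2$ regularity. On each disc we then have $A=1-\nu^{-1}\Delta$, where $\Delta$ is Euclidean and $\nu\sim1$ is Lipschitz. We work in fixed compact subsets of the discs.

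**(a)** Let $\lambda\ge BM$ be one of the $\lambda_i$ that occur. All the others satisfy $|\lambda_i^2-\lambda^2|\le4M^2$. We claim that every $f$ with spectrum in this window satisfies
$$\|f\|^2_{L^2(q)}\lesssim(M^{-1}+M/\lambda)\|f\|^2\tag{6}$$
on every square $q$ of side $1/M$.

Normalize $\|f\|=1$ and multiply $f$ by a fixed cutoff in the disc. Then $\|\nabla f\|\lesssim\lambda$, and $g=-\Delta f-\lambda^2\nu f$ has norm $\lesssim M^2+\lambda$. Center $q$ at $0$ and set $b=\arctan(Mx_1)$. Integration by parts gives
$$\operatorname{Re}\langle g,b\,\partial_1f+\tfrac12b'f\rangle=\int b'|\partial_1f|^2-\frac14\int b'''|f|^2+\frac{\lambda^2}2\int b\,\partial_1\nu\,|f|^2.$$
Thus $\int b'|\partial_1f|^2\lesssim\lambda^2+M^2\lambda$. The same holds in the variable $x_2$, so $\|\nabla f\|^2_{L^2(2q)}\lesssim\lambda^2/M+M\lambda$.

Now test the equation for $f$ against $\chi^2f$, where $\chi$ is a cutoff adapted to $q$. This gives
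$$\lambda^2\|f\|^2_{L^2(q)}\lesssim\|\nabla f\|^2_{L^2(2q)}+M^2+\lambda,$$
which proves (6).

Sobolev embedding in $y$ gives
$$\int_q|\Psi(x,x)|^2dx\lesssim M^2\sum_{|\beta|\le2}\int_q\|M^{-|\beta|}\partial_y^\beta\Psi(\cdot,y)\|^2_{L^2(q)}\,dy.$$
Apply (6) for each $y$ and sum over $q$. This proves (a).

**Localization for (b) and (c).** Let $1\le K\le M^{1/2}$. Take smooth cutoffs $\chi_\iota$ in the discs, at scale $1/K$ around points $x_\iota$, with bounded overlap, whose restrictions sum to $1$ on $\mathcal M$. Let $\kappa=\kappa_0(M(x-y)/K)$, where $\kappa_0\in C_c^\infty$ and $\kappa_0(0)=1$. Put $\Psi_\iota=\chi_\iota(x)\kappa\Psi$.

Write $O(X)$ for a family with $\ell^2_\iota L^2$ norm $\lesssim X$. Derivatives of $\Psi_\iota$ of order $r\le2$ are $O(M^r)$. Put $\omega'=\omega-(1\pm1)$ and $\omega_\iota=\nu(x_\iota)\omega'$, and note that $|\omega'|\lesssim M^2$.

Multiply the relation $(A_x\pm A_y-\omega)\Psi=O(1)$ by $\nu(x)$. On the support of $\Psi_\iota$ we have $|\nu(x)-\nu(y)|\lesssim K/M$ and $|\nu(x)-\nu(x_\iota)|\lesssim1/K$. Therefore
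$$(-\Delta_x\mp\Delta_y-\omega_\iota)\Psi_\iota=O(KM+|\omega'|/K)+\chi_\iota[-\Delta_x\mp\Delta_y,\kappa]\Psi.\tag{7}$$

Let $(\xi-\eta,\eta)$ be the variables dual to $(x,y)$, and let $p$ be the symbol of the operator on the left of (7). For any weight $W>0$, Cauchy–Schwarz gives
$$|\widehat{\Psi^\Delta_\iota}(\xi)|^2\lesssim I(\xi)\int|W\widehat\Psi_\iota|^2d\eta,\qquad I(\xi)=\int W^{-2}d\eta.\tag{8}$$

**(b)** Take $K=M^{1/2}$. The right side of (7) is $O(M^{3/2})$, so $W\widehat\Psi_\iota=O(1)$ for $W=1+|p|M^{-3/2}$. For fixed $\xi$ we have $p=2|\eta-\xi/2|^2+\text{const}$. Hence $I\lesssim M^{3/2}$, which proves (b).

**(c)** Take $K=R^{1/10}$. The commutator term in (7) equals
$$-2\chi_\iota\nabla_x\kappa\cdot(\nabla_x+\nabla_y)\Psi=(\nabla_x+\nabla_y)\cdot O(M/K)+O(M).$$
Here $p=|\xi|^2-2\xi\cdot\eta-\omega_\iota$, and $W\widehat\Psi_\iota=O(1)$ for
$$W=1+\frac{|\eta|^2+|\xi-\eta|^2}{M^2}+\frac{|p|}\Lambda,\qquad\Lambda=KM+\frac{M|\xi|+|\omega'|}K.$$
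Always $I\lesssim M^2$. We claim that $I\lesssim M^2K^{-1/4}$ when $|\xi|\ge K^2$. For such $\xi$ we have $\Lambda\lesssim(M|\xi|+|\omega'|)/K$.

The region $|\eta|+|\xi-\eta|\ge K^{1/4}M$ contributes $\lesssim M^2K^{-1/4}$. In the remaining region there are two cases.

* If $|\omega_\iota|\ge6K^{1/4}M|\xi|$, then $|p|\ge|\omega_\iota|/2\gtrsim K\Lambda$. The contribution is $\lesssim M^2K^{-3/2}$.
* Otherwise $\Lambda/|\xi|\lesssim MK^{-3/4}$. Integrating first in the direction of $\xi$ gives $\lesssim(\Lambda/|\xi|)K^{1/4}M\lesssim M^2K^{-1/2}$.

This proves the claim. Split $\Psi_\iota^\Delta$ at $|\xi|=K^2$, multiply both parts by a slightly larger cutoff, and sum over $\iota$. By (8), $\Psi^\Delta=f_1+f_2$ with $\|f_1\|\lesssim MK^{-1/8}$ and $\|f_2\|_{H^1}\lesssim MK^2$. Finally,
$$\|(1-Q)f_2\|\lesssim R^{-1/4}\|A^{1/8}f_2\|\lesssim MR^{-1/20}.\qquad∎$$

For $L<\lambda_j\le N$, put $\varphi_j(t)=S(t)e_j/\lambda_j$. By (2), pointwise,
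$$\Big|\sum_j\varphi_j^\pm y_j\Big|^2\lesssim\ell\sum_j|y_j|^2.\tag{9}$$

**Lemma 4.** Let $f_{\mathbf j}(t)=S(t)f_{\mathbf j}(0)\in E_N$ with $\sum\|f_{\mathbf j}\|^2=1$. In $L^2([0,1]\times\mathcal M)$,
$$\Big\|\sum\varphi_jf_j\Big\|\lesssim L^{-c},\qquad\Big\|(1-Q)\sum\bar\varphi_jf_j\Big\|\lesssim R^{-c}.\tag{10}$$
For fixed $n\ge2$ and any signs,
$$\Big\|\sum\varphi_{j_1}^\pm\cdots\varphi_{j_n}^\pm f_{\mathbf j}\Big\|\lesssim L^{-c}.\tag{11}$$

*Proof.* Restrict to $\lambda_j\in(M/2,M]$. There are only $O(\ell)$ dyadic blocks. The sums in (10) are $(e^{-it(A_x\pm A_y)}\Psi)^\Delta$ with $\|\Psi\|\lesssim1/M$.

Decompose $\Psi$ into resonant pieces indexed by $\omega\in\mathbb Z$. Insert a Schwartz time weight of modulus at least $1$ on $[0,1]$, with compactly supported Fourier transform. The pieces become almost orthogonal in time, so Lemma 3 applies to the space-time norm.

Split $f_j$ at frequency $BM$. By (a), the high part contributes $\lesssim(B^{-1}+L^{-1})^{1/2}$ for either sign. The low part contributes $\lesssim BL^{-1/4}$ by (b), or $\lesssim BR^{-1/80}$ by (c). Taking $B=L^{1/8}$, respectively $B=R^{1/160}$, proves (10).

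By (9), it suffices to prove (11) for $n=2$. If one sign is $+$, use (9) and (10). For $\sum\bar\varphi_j\bar\varphi_kf_{jk}$, restrict $j$ and split $f_{jk}$ as before. The high part contributes $\lesssim\ell^{1/2}(B^{-1}+L^{-1})^{1/2}$.

For the low part, write $f_{jk}=\sum_{\lambda_i\le BM}c_{ijk}S(t)e_i$. The sum becomes
$$\sum_iS(t)e_i\cdot\overline{\sum_k\varphi_k\tilde f_{ik}},\qquad\tilde f_{ik}=\sum_j\bar c_{ijk}\varphi_j.$$
The free waves $\tilde f_{ik}$ have $\ell^2$ norm $\lesssim1/M$. Cauchy–Schwarz in $i$, together with (2) and (10), gives the bound $BL^{-c}$. Take $B$ to be a small power of $L$. ∎

## 4. A good set of data

For $u\in E_N$ write $v=P_Lu$, $h=u-v$ and $Z_{\alpha\beta}=Z^L_{\alpha\beta}$. Define
$$|v|_L=\sup_{|t|\le1}\big(\|S(t)v\|_\infty+L^{-1}\|\nabla S(t)v\|_\infty\big).$$
Write $X\lessapprox X'$ for $X\le(\log L)^CX'$. If $|v|_L\lesssim(\log L)^2$, then (2) gives
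$$\|Z_{\alpha\beta}(S(t)u)\|_\infty+L^{-1}\|\nabla Z_{\alpha\beta}(S(t)u)\|_\infty\lessapprox1\qquad(|t|\le1).\tag{12}$$

By (3), $F_N=F^{(0)}+F^{(1)}+F^{(2)}$. Here $F^{(0)}=Z_{01}$, $F^{(1)}=Z_{11}h+Z_{02}\bar h$, and $F^{(2)}$ collects the Wick powers of $h$ of degree at least two. Put $\Pi=P_N-P_{L^2}$.

Regard $E_N$ as a real Hilbert space. Define $J_t(h):L^2(\mathcal M;\mathbb R)\to E_N$ and its adjoint by
$$J_t(h)\phi=S(-t)P_N\big(S(t)h\cdot Q\phi\big),\qquad J_t(h)^*f=Q\operatorname{Re}\big(\overline{S(t)h}\,S(t)f\big).$$
Thus $-iJ_t(h)\phi$ is the response of $h$ to the real potential $Q\phi$. By (5), $\|J_t(h)\|\le|S(t)h|_Q$.

Fix a large constant $C_0$, and then $C_1$ large depending on $C_0$. Put $Y=(\log L)^{C_0}$, $\tau=\ell^{-C_1}$, $\tau'=R^{-2}$, and
$$\mathcal L(u)=\frac1\tau\int_0^\tau S(-r)P_N\,DF_N(S(r)u)\,S(r)\,dr.$$

Let $\mathcal G$ be the set of $u\in E_N$ such that $|v|_L\le2(\log L)^2$ and the following hold for all $|t|,|s|\le1$:

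* **(G1)** $\|S(t)u\|_\infty+\|S(t)P_NF_N(u)\|_\infty\le\ell^{C_0}$.
* **(G2)** $|S(t)P_{L^2}h|_Q\le Y$, and $|S(t)h|_Q+|S(t)\Pi F^{(1)}(u)|_Q\le Y\ell^{1/2}$.
* **(G3)** $\big\|\frac1{\tau'}\int_0^{\tau'}S(-r)P_NF^{(2)}(S(r)u)\,dr\big\|\le R^{-2}$.
* **(G4)** $\big\|\mathcal L(u)-\frac2\tau\int_0^\tau J_r(h)Z_{22}(S(r)u)J_r(h)^*dr\big\|\le Y\ell^{1/2}$.
* **(G5)** $\|J_t(h)^*\,i\,J_s(h)\|\le R^{-1}$.

**Proposition 5.** The set $\mathcal B=\{u\in E_N:|v|_L\le2(\log L)^2\}\setminus\mathcal G$ is negligible for $\mu$.

*Proof.* Condition on $v$, so that (12) holds and $S(t)h=\sum g_j\varphi_j(t)$. Discard the negligible event $\|u\|>N$. All quantities are then Hölder continuous in $t,s,x$ with constants $N^C$. By taking nets, it suffices to treat fixed $t,s,x$.

**(G1).** This part needs no conditioning. For a unit $\ell^2$ array $(c_{\mathbf j})$ and $n\ge1$, let $\psi=\sum c_{\mathbf j}\prod_{i=1}^n(e_{j_i}/\lambda_{j_i})$, with $\lambda_{j_i}\le N$. Leibniz's rule and Cauchy–Schwarz in the undifferentiated factors give $\|A^{1/2}\psi\|\lesssim\ell^{(n-1)/2}$. Moreover,
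$$|S(t)P_N\psi(x)|\le\sigma_N(x)^{1/2}\|A^{1/2}\psi\|.\tag{13}$$
By duality, $S(t)P_N({:}u^a\bar u^b{:})(x)$ has variance $\lesssim\ell^{a+b}$ for $a+b\ge1$. Hypercontractivity proves (G1).

**(G2).** Each of the three functions has the form $y=\mathcal Th$, with $\mathcal T$ real-linear and $\|\mathcal T\|\lessapprox1$. The first two have pointwise variances $\lesssim\log L$ and $\lesssim\ell$.

For $\psi$ with spectrum above $L$, (12) gives $\|A^{1/2}(Z_{\alpha\beta}\psi)\|\lessapprox\|A^{1/2}\psi\|$. So (13) shows that the third function has pointwise variance $\lessapprox\ell$.

The variable $(Q|y|^2(x))^{1/2}$ has mean at most $\sup_{x'}(\mathbb E|y(x')|^2)^{1/2}$. By (5), its Lipschitz constant in $(g_j)$ is $\lessapprox R/L$. Gaussian concentration proves (G2), and in fact gives $|S(t)h|_Q\lesssim\ell^{1/2}$.

**(G3).** Consider one Wick monomial of $F^{(2)}$. The $L^2(\mu;L^2)$ norm of its average is bounded by a constant times the $\ell^2L^2$ norm of its chaos coefficients. Pair these with a unit family $(w_{\mathbf j})$, evolved by $S(r)$. The result is
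$$\frac1{\tau'}\int_0^{\tau'}\!\!\int Z\sum\varphi^\pm_{j_1}\cdots\varphi^\pm_{j_n}\bar w_{\mathbf j},\qquad n\ge2.$$
By (11) this is $\lessapprox R^2L^{-c}$. Hypercontractivity proves (G3).

**(G4).** We have $DF_N(u)f=Z^N_{11}f+Z^N_{02}\bar f$. By (3), $\langle\mathcal L(u)f,w\rangle$ is a finite sum of forms
$$\frac1\tau\int_0^\tau\!\!\int Z\,{:}h^a\bar h^b{:}\,f^\pm\bar w,\qquad\|Z\|_\infty\lessapprox1,$$
where $h,f,w$ now denote free waves. Call a bound *small* if it is $O(\ell^CR^{-c})$. By Lemma 2, a form all of whose splittings are small has norm $o(1)$ outside a negligible event.

If a splitting places at least two Gaussian indices on one side, it is small by Cauchy–Schwarz, (9) and (11). This handles $a+b\ge3$.

For $a+b=2$, the remaining splittings give
$$\frac1\tau\int_0^\tau\!\!\int Z\Big(\sum\varphi_j^\pm f_j^\pm\Big)\Big(\sum\varphi_k^\pm\bar w_k\Big).$$
By the first bound in (10), this is small unless the two signs are opposite in each bracket. That happens only for one splitting of $Z_{22}{:}|h|^2{:}f\bar w$ and two splittings of $\frac12Z_{22}h^2\bar f\bar w$. From these two integrands subtract, respectively,
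$$Z_{22}\,Q(\bar hf)\,Q(h\bar w)\qquad\text{and}\qquad Z_{22}\,Q(h\bar f)\,Q(h\bar w).\tag{14}$$
Symmetrize the second in its two Gaussian indices. The sum of the two integrals is exactly $\langle2J_rZ_{22}J_r^*f,w\rangle$.

In each exceptional splitting, the matching term of (14) leaves an integrand of the form $Z(y_1y_2-Qy_1\,Qy_2)$. This is small by (9) and the second bound in (10).

For the rest of (14), use the Hilbert–Schmidt bound
$$\sum_j\|Q(\varphi_j^\pm f)\|^2\le L^{-2}\iint Q(x,y)^2|f(y)|^2\,dx\,dy\lesssim R^2L^{-2}\|f\|^2.$$
The expectation and the crossed splitting are therefore $\lessapprox R^2/L^2$. By (9), the splittings with both indices on one side are $\lessapprox\ell^{1/2}R/L$. So, after subtracting (14), the terms with $a+b\ge2$ have norm $o(1)$.

The same argument with $Z=1$ shows, for all $\|f\|=1$, that
$$\frac1\tau\int_0^\tau\!\!\int|h|^2|f|^2\le\sup\sigma_N+\frac1\tau\int_0^\tau\|Q(\bar hf)\|^2dr+o(1)\lesssim\ell.$$
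By Cauchy–Schwarz, the terms with $a+b=1$ have norm $\lessapprox\ell^{1/2}$. Those with $a+b=0$ have norm $\lessapprox1$. This proves (G4).

**(G5).** This is the unitarity cancellation. Let $q_k=e^{-\lambda_k^2/R^2}$, and let $m_k(t)=S(-t)P_Ne_kP_NS(t)$, where $e_k$ acts by multiplication. This operator is self-adjoint, with norm $\lesssim\lambda_k$. Up to sign, the matrix entries of $J_t^*iJ_s$ are
$$q_kq_l\operatorname{Im}\langle m_l(s)h,m_k(t)h\rangle.$$

Let $G=A^{-1}(P_N-P_L)$ be the covariance of $h$. The inner product has standard deviation at most $\|G\|_{HS}\|m_k\|\|m_l\|\lesssim\lambda_k\lambda_l/L$. By self-adjointness, its imaginary part has mean
$$\frac1{2i}\operatorname{tr}\big(m_k(t)[m_l(s),G]\big).$$

We bound the commutator in the trace norm $\|\cdot\|_1$. We have $\|(A-\lambda_j^2)(e_le_j)\|\lesssim\lambda_l^C\lambda_j$. Hence $\|(1-P_\lambda)(e_le_j)\|\lesssim\lambda_l^C\lambda^{-1/2}$ when $\lambda_j\le\lambda-\sqrt\lambda$. By Weyl's law, there are $O(\lambda^{3/2})$ other indices with $\lambda_j\le\lambda$. Thus $\|[P_\lambda,e_l]\|_{HS}\lesssim\lambda_l^C\lambda^{3/4}$. The rank is $O(\lambda^2)$, so $\|[P_\lambda,e_l]\|_1\lesssim\lambda_l^C\lambda^{7/4}$. Since
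$$G=\int_L^\infty2\lambda^{-3}(P_{\min(\lambda,N)}-P_L)\,d\lambda,$$
we obtain $\|[G,e_l]\|_1\lesssim\lambda_l^CL^{-1/4}$.

Summing over $k,l$ gives $\mathbb E\|J_t^*iJ_s\|_{HS}^2\lesssim R^CL^{-1/2}$. Hypercontractivity proves (G5). ∎

## 5. The linearized flow

**Proposition 6.** There is $k_0$ with the following property. Fix $T$, let $N$ be large, and let $T'\le T$. If $u(t)=\Phi_N^tu_0$ stays within $L^2$ distance $N^{-k_0}$ of $\mathcal G$ for $0\le t\le T'$, then
$$\sup_{0\le t\le T'}\|D\Phi_N^t(u_0)\|\le\exp(\ell^{9/10}).$$

*Proof.* The quantities defining $\mathcal G$ are $N^C$-Lipschitz on $\{\|u\|\le N\}$. For large $k_0$, every $u(t)$ therefore satisfies the defining inequalities with their right sides doubled.

Put $T_1=\ell^{-4/5}$. We show that the linearized propagator over any interval of length at most $T_1$ has norm at most $\ell$. This suffices, because $\ell^{1+T/T_1}\le\exp(\ell^{9/10})$. Translate the interval so that it starts at $0$.

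**Step 1.** For $t\le t'$ in the interval, we claim that
$$|S(t'-t)h(t)-S(t')h(0)|_Q\lesssim Y.\tag{15}$$
Frequencies at most $L^2$ are covered by (G2). The rest of the difference is $-i\int_0^tS(t'-r)\Pi F_N(u(r))\,dr$, which has three parts.

* By (G2), $F^{(1)}$ contributes $\lesssim T_1Y\ell^{1/2}\le Y$.
* The function $F^{(0)}$ contains a factor $v$, so it lies in $D(A^{1/2})$. By (12), $\|\Pi F^{(0)}\|\lessapprox L^{-1}$. By (5), its contribution is $o(1)$.
* For $F^{(2)}$, cut $[0,t]$ into steps of length $\tau'$. On each step, replace $u$ by its free evolution from the left endpoint. By (G1) and the bound on $|v|_L$, this changes $F^{(2)}$ by $O(\tau'\ell^C)$ in $L^2$. Use (G3) on complete steps, and the bound $\|F^{(2)}\|\le\ell^C$ on the last one. The integral is $O(\ell^CR^{-2})$ in $L^2$, so by (5) it contributes $o(1)$.

**Step 2.** Let $w$ solve the linearized equation, and put $y(t)=S(-t)w(t)$ and $t_k=k\tau$. By (G1) and Duhamel's formula, $\|DF_N(u(t))\|\le\ell^C$ and
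$$\|u(t_k+r)-S(r)u(t_k)\|_\infty\lesssim\tau\ell^{C_0}\qquad(0\le r\le\tau).$$
Hence
$$y(t_{k+1})=\big(1-i\tau S(-t_k)\mathcal L(u(t_k))S(t_k)+O(\tau^2\ell^C)\big)y(t_k).$$
Here $C$ does not depend on $C_1$, and we choose $C_1\ge C$.

Write $J_t=J_t(h(0))$. By (15), $\|S(-t_k)J_r(h(t_k))-J_{t_k+r}\|\lesssim Y$. Then (G2) and (G4) give
$$y(t_{k+1})=(1+\tau\mathcal C_k+\tau\mathcal D_k)y(t_k),\qquad\mathcal C_k=-\frac{2i}\tau\int_{t_k}^{t_{k+1}}J_tZ(t)J_t^*\,dt,$$
where $Z(t)$ is real, $\|Z(t)\|_\infty\lesssim Y$, and $\|\mathcal D_k\|\lesssim Y^3\ell^{1/2}$.

**Step 3.** A product of $p$ operators $\mathcal C_k$ contains $p-1$ factors $J_t^*iJ_s$. By (G5), its norm is at most $CY^3\ell\,(CY/R)^{p-1}$. Expanding, every product of consecutive factors $1+\tau\mathcal C_k$ has norm at most
$$\Gamma=CY^3\ell\,T_1=CY^3\ell^{1/5}.$$
Now expand the full product in the $\mathcal D_k$. Its norm is at most
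$$\Gamma\exp(C\Gamma T_1Y^3\ell^{1/2})\le\Gamma\exp(CY^6\ell^{-1/10})\le2\Gamma.$$
A final incomplete step costs a constant factor. Since $\Gamma\ll\ell$, the proof is complete. ∎

## 6. Comparison with the Galerkin flow

Fix $T$ and $C_*$, and let $N\le N'\le\infty$. Let $u$ be a process on $[0,T]$ with continuous coordinates and $\operatorname{Law}(u(t))\le C_*\rho_{N'}$. Assume that it solves $i\partial_tu=Au+F_{N'}(u)$ in the modes $\lambda_j\le N'$. All estimates below are uniform in $N'$ and $u$.

For finite $2\le K\le N'$, the $L^p(\mu)$ norms of $\|P_K(Au+F_{N'}(u))\|$ are $O_p(K^3)$. Therefore, outside an event of probability $O_k(K^{-k})$,
$$\int_0^T\|\partial_tP_Ku\|^2dt\le K^8.\tag{16}$$
So $P_Ku$ is $\frac12$-Hölder with constant $K^4$. Gaussian tail bounds, (4) and a net in time now give the following.

* The event $\Omega_L=\{\sup_t|P_Lu(t)|_L\le(\log L)^2\}$ has probability $1-O_k(L^{-k})$.
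* Outside a negligible event, $\sup_t\|P_Nu(t)\|\le N$.
* If $N'=\infty$, then almost surely, for each $\varepsilon>0$ and all large $j$,
$$\sup_t|\langle u(t),e_j\rangle|\le\lambda_j^{-1+\varepsilon}.\tag{17}$$

**Proposition 7.** Let $0<\varepsilon<1/4$. On $\Omega_L$, outside a negligible event,
$$\sup_{0\le s\le r\le T}\ \max_{\lambda_j\le N}|\langle\Phi_N^{r-s}P_Nu(s)-u(r),e_j\rangle|\le N^{-1+3\varepsilon}.$$

*Proof.* Put $x(s)=P_Nu(s)$ and $\mathcal E=P_N(F_{N'}-F_N)$. For $(s,r)\in[0,T+1]\times[0,T]$, define
$$\gamma(s,r)=\begin{cases}x(r),&r\le s,\\ \Phi_N^{r-s}x(s),&r\ge s.\end{cases}$$
The chain rule gives the Alekseev–Gröbner identity
$$\partial_s\gamma(s,r)=D\Phi_N^{r-s}(x(s))\big(-i\mathcal E(u(s))\big),\qquad s<r.\tag{18}$$

**The error term.** Let $\mathcal S_s$ be the set of $x\in E_N$ with $\|x\|\le N$ and $\sup_{0\le r\le T-s}\|D\Phi_N^r(x)\|\le N^\varepsilon$. Define
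$$\Theta_s(u)=\mathbf 1_{\mathcal S_s}(P_Nu)\sup_{0\le r\le T-s}\ \max_{\lambda_j\le N}|\langle D\Phi_N^r(P_Nu)(i\mathcal E(u)),e_j\rangle|.$$
For fixed $r$ and $j$, the real and imaginary parts have the form $\operatorname{Re}\langle\mathcal E,\zeta\rangle$. Here $\zeta$ depends only on $P_Nu$ and has norm at most $N^\varepsilon$, so Lemma 1 applies.

On $\mathcal S_s$, the map $r\mapsto D\Phi_N^r$ is $N^C$-Lipschitz. A net in $r$ and large moments therefore give $\|\Theta_s\|_{L^p(\mu)}\lesssim_pN^{-1+2\varepsilon}$ for all $p<\infty$. Thus, outside a negligible event,
$$\int_0^T\Theta_s(u(s))\,ds\le N^{-1+3\varepsilon},\qquad\int_0^T\|\mathcal E(u(s))\|^2ds\le N^8.\tag{19}$$

**The bad set.** Proposition 5, the invariance of $\rho_N$ and (4) show that the event $\gamma(s,r)\in\mathcal B$ is negligible, uniformly in $(s,r)$. Fix a large $k_1$. By Fubini's theorem and Markov's inequality, outside a negligible event,
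$$\operatorname{Leb}\{(s,r):\gamma(s,r)\in\mathcal B\}\le N^{-k_1}.\tag{20}$$

**Continuity argument.** Work on $\Omega_L$, and assume (19), (20), (16) with $K=N$, and $\sup\|x(s)\|\le N$. Let $s_*\in[0,T]$ be minimal such that $x(s)\in\mathcal S_s$ for all $s\in[s_*,T]$. It exists because the condition is closed and holds at $s=T$.

For $s\ge s_*$, (18) and (19) give
$$|\langle\gamma(s,r)-x(r),e_j\rangle|\le N^{-1+3\varepsilon}.\tag{21}$$
Since $L=N^{o(1)}$, it follows that $|P_L\gamma(s,r)|_L\le2(\log L)^2$. Hence $\gamma(s,r)\in\mathcal G\cup\mathcal B$.

By (16), (18), (19) and the Galerkin equation, $\gamma$ is $\frac12$-Hölder on $[s_*,T+1]\times[0,T]$ with constant $N^C$. If $k_1$ is large enough, (20) then places every point $\gamma(s_*,r)$ within $N^{-k_0}$ of $\mathcal G$. Proposition 6 gives
$$\sup_{0\le r\le T-s_*}\|D\Phi_N^r(x(s_*))\|\le\exp(\ell^{9/10})\le\tfrac12N^\varepsilon.$$
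By continuity, this contradicts minimality unless $s_*=0$. So (21) holds for all $s$. ∎

## 7. Proof of the theorem

Time translation and the symmetry $u(t)\mapsto\bar u(-t)$ extend §6 to both time directions on $[-T,T]$.

**Existence of a dominated solution.** Put
$$u^N(t)=\Phi_N^tP_Nu_0+S(t)(1-P_N)u_0.$$
If $u_0$ has law $\rho_N$, then so does each $u^N(t)$. Apply Proposition 7 to $u^{N'}$ with $N'\ge N$, and use that $\rho_{N'}\to\rho$ in total variation. Each coordinate of $u^N$ is then Cauchy in $\rho$-probability in $C[-T,T]$. The limit $u$ satisfies $u(0)=u_0$ and has law $\rho$ at every time.

To pass to the limit in the equation, fix $K$ and replace both $F_N(u^N)$ and $F_\infty(u)$ by $F_K$ of the same argument. By Lemma 1, in each coordinate the time-integrated errors have mean $O(K^{-1/2})$, under $\rho_N$ and $\rho$ respectively. The function $F_K$ depends continuously on finitely many coordinates. Letting $N\to\infty$ and then $K\to\infty$ shows that $u$ solves (1).

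**Almost sure convergence.** Now let $u$ be any dominated solution. Apply the Borel–Cantelli lemma to the events $\Omega_L^c$ over dyadic $L$, and to the negligible events of Proposition 7 over all integers $N$. Combine the resulting bound with (17) and with $\sum_{\lambda_j\le N}\lambda_j^{-2s}\lesssim N^{2-2s}\log N$.

Almost surely, $u\in C(\mathbb R;H^{0-})$, and for all $T,\varepsilon>0$, $0<s\le1$ and all large $N$,
$$\sup_{|t|,|t'|\le T}\|\Phi_N^{t'-t}P_Nu(t)-u(t')\|_{H^{-s}}\le N^{-s+\varepsilon}.\tag{22}$$

**The flow.** Let $\Sigma$ be the set of $u_0\in H^{0-}$ with the following two properties:

* the limit $u(t)=\lim_N\Phi_N^tP_Nu_0$ exists in $H^{0-}$, locally uniformly in $t$;
* $\Phi_N^{t'}P_Nu(t)\to u(t+t')$ in $H^{0-}$, locally uniformly in $(t,t')$.

This is a Borel set. Define $\Phi^tu_0=u(t)$ on it. If $u_0\in\Sigma$, then $u(t)\in\Sigma$, with trajectory $u(t+\cdot)$. This gives the invariance of $\Sigma$ and the group law.

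By (22), every dominated solution almost surely starts in $\Sigma$ and equals $\Phi^tu(0)$. This proves part 3. Applying it to the solution constructed above shows that $\rho(\Sigma)=1$, that $\Phi^t$ preserves $\rho$, and that $\Phi^tu_0$ solves (1) almost surely. This proves part 1. Part 2 is (22) with $t=0$. ∎
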